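\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\TG}{\mathcal{T}}
\newcommand{\dT}{d_{\mathcal{T}}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title[A distance formula for $\Out(F_n)$]{A distance formula for the
outer automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that word length in $\Out(F_n)$ with respect to the set of all
transvections is comparable to the sum of the large projections to the free
splitting graphs of the free factors of $F_n$. Folding paths are
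quasi-geodesics for this metric, and the metric embeds equivariantly and
quasi-isometrically into a finite product of hyperbolic spaces. For $n\geq 5$
the ordinary word metric has no such embedding: no power of a Nielsen
automorphism is loxodromic for any action of any finite index subgroup of
$\Out(F_n)$ on a hyperbolic space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{rose} for the free group $F_n$ of rank $n\geq 2$ is a free basis,
considered up to conjugation, reordering and inversion of basis elements. A
\emph{transvection} replaces one element $t$ of a basis by $tw$ or by $wt$,
where $w$ is an arbitrary word in the other basis elements. If $w$ has length
one, it is a \emph{Nielsen automorphism}.

The \emph{transvection graph} $\TG$ has the roses as its vertices, and two
roses are adjacent if they differ by a transvection. Let $\dT$ be its metric.
Up to quasi-isometry, $\dT$ is the word metric on $\Out(F_n)$ for the infinite
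generating set made of the transvections and the signed permutations of a
fixed basis. Thus twisting an edge by any amount has unit cost. In this respect
$\TG$ resembles the pants graph of a surface.

The \emph{free splitting graph} $\FS(B)$ of a free group $B$ of rank at least
two has as vertices the nontrivial minimal simplicial $B$-trees with trivial
edge stabilizers, up to subdivision. Two trees are adjacent if one collapses
onto the other. This graph is hyperbolic \cite{HM13}. If $B$ is a free factor
of $F_n$ and $G$ is a rose, or any marked graph, then the minimal $B$-invariant
subtree of the universal covering of $G$ is a vertex $\pi_B(G)$ of $\FS(B)$. We
write $d_B(G,G')$ for the distance between $\pi_B(G)$ and $\pi_B(G')$.

Hyperbolic graphs of this kind were introduced in order to transfer the theory
of the curve graph to $\Out(F_n)$. One step in this program was the
description of the Gromov boundary of the free factor graph by Hamenst\"adt
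\cite{H12} and by Bestvina and Reynolds \cite{BR15}. For surfaces, the theorem
which converts the hyperbolic graphs into global geometry is the distance
formula of Masur and Minsky \cite{MM00}. It has one version for the mapping
class group and one, without annuli, for the pants graph. We prove the analog
of the second version, and we show that for $n\geq 5$ the first has no
equivariant analog.

Put $[x]_K=x$ if $x\geq K$ and $[x]_K=0$ otherwise.

\begin{theorem}\label{formula}
For every $n\geq 2$ there is a number $K_0$, and for every $K\geq K_0$ there is
a number $C$, such that any two roses $G,G'$ satisfy
\[\frac1C\sum_B[d_B(G,G')]_K-C\;\leq\;\dT(G,G')\;\leq\;
C\sum_B[d_B(G,G')]_K+C.\]
The sums run over the conjugacy classes of free factors $B$ of rank at least
two, including $F_n$ itself.
\end{theorem}

The projections $\pi_B$ were studied by Bestvina and Feighn \cite{BF14b}; see
also \cite{T14,HH24}. They used them to construct an action of $\Out(F_n)$ on a
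finite product of hyperbolic spaces in which every exponentially growing
element has positive translation length. The first inequality in Theorem
\ref{formula} follows from their work by a standard argument. The second
inequality is the new one. It determines exactly which part of the geometry of
$\Out(F_n)$ their action sees.

\begin{theorem}\label{embedding}
\begin{enumerate}
\item Folding paths in Outer space project to reparametrized quasi-geodesics in
$\TG$, with constants depending only on $n$.
\item An orbit map of the Bestvina--Feighn action is a quasi-isometric
embedding of $(\Out(F_n),\dT)$ into a finite product of hyperbolic spaces.
\end{enumerate}
\end{theorem}

For the mapping class group, adding the annuli gives an action on a finite
product of hyperbolic spaces whose orbit maps are quasi-isometric embeddings
for the word metric \cite{BBF15,BBF21}. The exponential Dehn function of
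$\Out(F_n)$ \cite{BV12} shows that $\Out(F_n)$ is not hierarchically hyperbolic
for $n\geq 3$, but it does not exclude such an action. The next result does.

\begin{theorem}\label{invisible}
Let $F_n=\langle t,u,x,y\rangle * A$ with $n\geq 5$, let $w\in A$, and let
$\tau$ be the transvection $t\mapsto tw$. If a finite index subgroup of
$\Out(F_n)$ acts isometrically on a hyperbolic geodesic space, then no power of
$\tau$ is loxodromic.

In particular, for $n\geq 5$ no finite index subgroup of $\Out(F_n)$ acts
diagonally on a finite product of hyperbolic spaces with orbit maps which are
quasi-isometric embeddings for the word metric.
\end{theorem}

Consequently no system of hyperbolic projections to which the construction of
\cite{BBF15} applies can give a distance formula for the word metric, and
$\Out(F_n)$ does not have property (QT) of \cite{BBF21}. In a stable range we
can say precisely which elements are seen by hyperbolic spaces.

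\begin{theorem}\label{stable}
Let $F_n=A*A'$ where the rank of $A'$ is at least four. Extend $\Phi\in\Aut(A)$
by the identity on $A'$. Then some power of $\Phi$ is loxodromic for some
action of a finite index subgroup of $\Out(F_n)$ on a hyperbolic space if and
only if $\Phi$ grows exponentially.
\end{theorem}

Theorems \ref{invisible} and \ref{stable} say nothing about embeddings which
are not equivariant, and they do not cover $n=3,4$.

The proof of Theorem \ref{formula} does not use hierarchies. Instead we apply
Ramsey's theorem to the transition matrices along a folding path. This produces
a long subsequence which behaves like the iterates of one relative train track
map. If there is no exponential stratum, then the graphs in the subsequence are
close in $\TG$. If there is one, then the returns of an edge to itself span a
free factor $B$, and the path moves in $\FS(B)$. The last assertion is a
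finite, non-periodic version of the theorem of Handel and Mosher that a filling
lamination gives a loxodromic element \cite{HM19}. The idea of attaching a free
factor to a path by means of its self-overlaps is also theirs; see \cite{HM26}
for an overview of their work. Our proof of the assertion is a short argument
about the order of edges along paths.

The commutation relations behind Theorem \ref{invisible} go back to Gersten
\cite{Ge94}. Bridson \cite{Br11} proved corresponding statements for semisimple
actions of the full group on ${\rm CAT}(0)$ spaces and for homomorphisms from
finite index subgroups to $\mathbb{Z}$. Our computation in a finite cover is
related to work of Farb and Hensel \cite{FH17}.

Section \ref{transvection} gives a criterion for two graphs to be close in
$\TG$. In Section \ref{projections} we recall the results of \cite{BF14b} and
derive the lower bound for $\dT$. Section \ref{progress} contains the main
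argument. Theorems \ref{formula} and \ref{embedding} are proved in Section
\ref{folding}, and Theorems \ref{invisible} and \ref{stable} in Section
\ref{actions}.

\section{The transvection graph}\label{transvection}

A \emph{marked graph} is a finite connected graph $G$ whose fundamental group
is identified with $F_n$ up to conjugation. In this section we allow vertices
of valence one and two. Collapsing a maximal tree in $G$ gives a rose. There
are only finitely many homeomorphism types of cores of marked graphs. Hence any
two roses obtained from $G$ are at bounded distance in $\TG$. We choose one of
them for each $G$ and use it to define $\dT(G,G')$ for marked graphs. There is
then a number $c=c(n)$ such that $\dT(G,G')\leq c$ whenever $G,G'$ can be
turned into the same graph by collapsing forests.

The non-contractible components of a subgraph $X\subset G$ define a \emph{free
factor system} $\F(X)$, that is, a set of conjugacy classes of free factors.
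Write $\F\sqsubset\F'$ if each member of $\F$ is conjugate into a member of
$\F'$. In this case the members of $\F$ which lie in a given $A'\in\F'$ form a
free factor system of $A'$. Therefore
\begin{equation}\label{complexity}
\sum_{A\in\F}(2\,{\rm rk}\,A-1)\leq\sum_{A'\in\F'}(2\,{\rm rk}\,A'-1),
\quad\text{with equality only if }\F=\F'.
\end{equation}

A \emph{filtration} of $G$ is a chain of subgraphs $X_0\subset\dots\subset
X_r=G$ such that $X_0$ is the vertex set and $X_{k+1}$ is obtained from $X_k$
by adding at most one edge.

\begin{lemma}\label{flag}
There is a number $C_1=C_1(n)$ with the following property. If the marked
graphs $G,G'$ have filtrations $(X_k),(X'_k)$ with $\F(X_k)=\F(X'_k)$ for all
$k$, then $\dT(G,G')\leq C_1$.
\end{lemma}
\begin{proof}
We use induction on $n$. In rank one there is only one rose. Let $n\geq 2$ and
let $k$ be maximal with $\F(X_k)\neq\{F_n\}$. Then $X_{k+1}$ contains the core
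of $G$, and the edge added to $X_k$ lies in the core. Thus either
$\F(X_k)=\{A\}$ with $A$ of rank $n-1$, or $\F(X_k)=\{A_1,A_2\}$ with
$F_n=A_1*A_2$.

Each non-contractible component of $X_k$ or of $X'_k$ inherits a filtration.
Free factors are malnormal, so the induced filtrations of corresponding
components define the same free factor systems. The induction hypothesis
applies to these components. Moreover, a transvection of a basis of $A$ or
$A_i$ extends to a transvection of an adapted basis of $F_n$.

In the first case, $G$ and $G'$ give bases $(\mathcal{A},t)$ and
$(\mathcal{A}',t')$ where $\mathcal{A},\mathcal{A}'$ are bases of $A$. After a
bounded number of transvections and a conjugation we may assume that
$\mathcal{A}=\mathcal{A}'$. Any two free complements of $A$ satisfy $t'\in
At^{\pm1}A$, so two more transvections suffice.

In the second case, the decomposition $F_n=A_1*A_2$ is determined up to
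simultaneous conjugation by the conjugacy classes of $A_1,A_2$. After a bounded
number of transvections, the two bases are therefore of the form
$(\mathcal{A}_1,\mathcal{A}_2)$ and
$(a_1\mathcal{A}_1a_1^{-1},a_2\mathcal{A}_2a_2^{-1})$, where $\mathcal{A}_i$ is
a basis of $A_i$ and $a_i\in A_i$. Up to an inner automorphism of $F_n$,
conjugating $\mathcal{A}_1$ by $a_1$ is the same as conjugating $\mathcal{A}_2$
by $a_1^{-1}$. The latter takes $2\,{\rm rk}\,A_2$ transvections. The same
applies to $a_2$, so $2n$ more transvections suffice.
\end{proof}

\section{Subfactor projections}\label{projections}

We begin with the observation that the projections are uniformly Lipschitz.

\begin{lemma}\label{lipschitz}
If the roses $G,G'$ are adjacent in $\TG$, then $d_B(G,G')\leq 2$ for every
free factor $B$ of rank at least two.
\end{lemma}
\begin{proof}
Let $A$ be the factor spanned by the basis elements which the transvection does
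not change. The universal coverings of $G,G'$ collapse onto the same tree $S$,
the Bass--Serre tree of the splitting $F_n=A*$. If $B$ is conjugate into $A$,
then $\pi_B(G)=\pi_B(G')$. Otherwise both trees collapse onto the minimal
$B$-invariant subtree of $S$.
\end{proof}

A \emph{folding path} $(G_t)$ in Outer space is obtained by folding all illegal
turns of a train track structure with unit speed; see \cite[Section 2]{BF14a}
and \cite[Section 3]{H12}. We use the following properties. Each $G_t$ has a
train track structure with at least two gates at every point. For $s<t$ there
is a map $f_{st}:G_s\to G_t$, compatible with the markings, which sends legal
paths to legal paths without cancellation. Any rose, with suitable edge
lengths, is joined by a folding path to any point of Outer space
\cite[Proposition 2.5]{BF14a}.

A path in a metric space is a \emph{reparametrized $M$-quasi-geodesic} if it
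can be cut into pieces of diameter at most $M$ so that the sequence of division
points, including the endpoints, is an $M$-quasi-geodesic.

The \emph{color} of a free factor is its image in $H_1(F_n;\mathbb{Z}/2)$.
There are finitely many colors. For distinct conjugacy classes $B,B'$ of free
factors of the same color and of rank at least two, let
$\pi_B(B')\subset\FS(B)$ be the set of all $\pi_B(G)$ where $G$ is a marked
graph in which $B'$ is the fundamental group of a subgraph. If $P,Q$ are marked
graphs or such factors, then $d_B(P,Q)$ denotes the diameter of
$\pi_B(P)\cup\pi_B(Q)$.

\begin{theo}[Bestvina--Feighn \cite{BF14b}]\label{bf}
There is a number $M=M(n)$ such that the following holds for free factors of
rank at least two.
\begin{enumerate}
\item For every $B$ and every folding path $(G_t)$, the path
$t\mapsto\pi_B(G_t)$ is a reparametrized $M$-quasi-geodesic in $\FS(B)$.
\item If $B,B',B''$ are pairwise non-conjugate and have the same color, then
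$\pi_B(B')$ has diameter at most $M$, and
\[\min\{d_B(B',B''),\,d_{B'}(B,B'')\}\leq M.\]
\end{enumerate}
\end{theo}

We deduce the first inequality of Theorem \ref{formula}, by the argument which
is familiar from surfaces.

\begin{proposition}\label{lower}
There are numbers $K_0,C_2$ depending only on $n$ such that for all roses
$G,G'$ and all $K\geq K_0$,
\[\sum_B[d_B(G,G')]_K\leq C_2(\dT(G,G')+1).\]
\end{proposition}
\begin{proof}
Fix a rose. For each color of proper free factors of rank at least two, choose
three non-conjugate factors of this color. Each of them is carried by a
subgraph of a rose at bounded distance from the fixed one. Now translate by
$\Out(F_n)$ and use Lemma \ref{lipschitz}. Given any rose $H$ and distinct
classes $B,B'$ of the same color, we obtain a third class $B''$ of this color
for which $d_B(H,B'')$ and $d_{B'}(H,B'')$ are uniformly bounded. By Theorem
\ref{bf}(2) there is therefore a number $M'=M'(n)$ such that
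\begin{equation}\label{behrstock}
\min\{d_B(H,B'),\,d_{B'}(H,B)\}\leq M'.
\end{equation}

Let $K_0=8M'+4$, and let $G=H_0,\dots,H_m=G'$ be a geodesic in $\TG$. Consider
the classes $B$ with $d_B(G,G')\geq K_0$. Call such a class \emph{active} at
$i$ if both $d_B(H_i,G)$ and $d_B(H_i,G')$ exceed $2M'$. By Lemma
\ref{lipschitz}, the class $B$ is active at no fewer than
\[\tfrac12(d_B(G,G')-4M')-1\geq\tfrac14d_B(G,G')\]
indices.

Suppose that two distinct classes $B,B'$ of the same color are active at $i$.
By (\ref{behrstock}) we may assume that $d_B(H_i,B')\leq M'$. Then $d_B(G,B')$
and $d_B(G',B')$ both exceed $M'$. By (\ref{behrstock}) again, $d_{B'}(G,B)$
and $d_{B'}(G',B)$ are at most $M'$. This gives $d_{B'}(G,G')\leq 2M'$, a
contradiction. So at most one class of each color is active at each index, and
the proposition holds with $C_2$ equal to four times the number of colors.
\end{proof}

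\section{Progress in a free splitting graph}\label{progress}

From now on, marked graphs have no vertices of valence one or two.

\begin{definition}\label{legal}
A \emph{legal sequence} of length $L$ consists of marked graphs $G_0,\dots,G_L$,
maps $g_i:G_i\to G_{i+1}$ compatible with the markings, and for each $i$ a
family of reduced edge paths in $G_i$, called \emph{legal}. We require the
following.
\begin{enumerate}
\item The map $g_i$ sends vertices to vertices and edges to possibly trivial
edge paths.
\item Edges and trivial paths are legal. Subpaths and inverses of legal paths
are legal.
\item If $e_1\cdots e_k$ is legal, then so is the concatenation
$g_i(e_1)\cdots g_i(e_k)$.
\end{enumerate}
\end{definition}

Write $g_{ij}:G_i\to G_j$ for the compositions. By (3), they involve no
cancellation on legal paths. In particular, a subsequence of a legal sequence
is a legal sequence. We use the same notation for equivariant lifts of the maps
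to the universal coverings $T_i$, and we call lifts of legal paths legal.

The goal of this section is the following dichotomy. The number $C_1$ is the
one from Lemma \ref{flag}.

\begin{proposition}\label{dichotomy}
For every $K$ there is a number $L=L(K,n)$ such that every legal sequence of
length $L$ contains graphs $G_i,G_j$ with $i<j$ for which one of the following
holds.
\begin{enumerate}
\item $\dT(G_i,G_j)\leq C_1$.
\item $d_B(G_i,G_j)\geq K$ for some free factor $B$ of rank at least two.
\end{enumerate}
\end{proposition}

We first treat a legal sequence with an edge which reproduces itself. Suppose
that oriented edges $e_i\subset T_i$ are given. For $i<j$ define the
\emph{return set}
\[R_{ij}=\{a\in F_n\mid g_{ij}(e_i)\text{ crosses }ae_j
\text{ in one of the two directions}\}.\]
An intersection of free factors is a free factor, so every subset of $F_n$ is
contained in a smallest one.

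\begin{lemma}\label{key}
Consider a legal sequence of length $L\geq 7$ with edges $e_i\subset T_i$, and
a free factor $B$. Suppose that for all $i<j$ the set $R_{ij}$ contains $1$ and
has at least two elements, and that $B$ is the smallest free factor containing
$R_{ij}$. Then $B$ has rank at least two, and $d_B(G_2,G_L)\geq L-6$.
\end{lemma}
\begin{proof}
For distinct oriented edges $x,y$ of a tree, write $x\prec y$ if some reduced
path begins with $x$ and ends with $y$. This relation is transitive, and it is
preserved by a collapse in which $x,y$ survive. If $x\prec ax$ for an
automorphism $a$ of the tree, then $a$ is hyperbolic, and the path from $x$ to
$ax$ lies on its axis.

Since there is no cancellation, $R_{ij}$ has at least $2^{j-i}$ elements. For
$j\geq 2$ the path $g_{0j}(e_0)$ thus crosses at least three $B$-translates of
$e_j$, and two of them in the same direction. So $e_j$ lies in the minimal
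$B$-invariant subtree $S_j$ of $T_j$.

Let $S$ be a nontrivial minimal simplicial $B$-tree with trivial edge
stabilizers. We allow vertices of valence two. Say that $e_j$ is
\emph{realized} in $S$ if there is an oriented edge $\epsilon$ of $S$ with the
following property. Whenever a legal path in $T_j$ crosses $be_j^{\eta}$ and
later crosses $b'e_j^{\eta'}$, where $b,b'\in B$ and $\eta,\eta'=\pm1$, we have
\[b\epsilon^{\eta}\prec b'\epsilon^{\eta'}.\]
Legal paths are reduced, so $e_L$ is realized in $S_L$.

\smallskip
\emph{Claim. Let $j\geq 1$, and suppose that one of the trees $S,S'$ collapses
onto the other. If $e_j$ is realized in $S$, then $e_{j-1}$ is realized in
$S'$.}
\smallskip

Assume first that $S$ collapses onto $S'$. We allow $S'=S$. Let $e_j$ be
realized by $\epsilon$. Let $b_1e_j^{\eta_1},\dots,b_ke_j^{\eta_k}$ be the
translates of $e_j$ crossed by $g_{j-1,j}(e_{j-1})$, in order. Then
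$\{b_1,\dots,b_k\}=R_{j-1,j}\subset B$ and
\[b_1\epsilon^{\eta_1}\prec\dots\prec b_k\epsilon^{\eta_k}.\]
Let $J$ be the reduced path in $S$ from the first to the last of these edges.
It contains all of them, and in particular it contains $\epsilon^{\pm1}$.

If $J$ were collapsed to a vertex $v$ of $S'$, then $b_lv=v$ for all $l$. The
stabilizer of $v$ is a proper free factor of $B$. This contradicts the
assumption on $R_{j-1,j}$. Hence $J$ contains an edge $\epsilon'$ which
survives in $S'$. Give it the orientation of $J$.

Suppose that a legal path crosses $be_{j-1}^{\eta}$ and later
$b'e_{j-1}^{\eta'}$. Its image in $T_j$ is legal. Since $\epsilon$ realizes
$e_j$, the last edge of $bJ^{\eta}$ precedes the first edge of $b'J^{\eta'}$ in
the order $\prec$. Therefore $b(\epsilon')^{\eta}\prec b'(\epsilon')^{\eta'}$
in $S$, and also in $S'$. So $\epsilon'$ realizes $e_{j-1}$ in $S'$.

If instead $S'$ collapses onto $S$, then the edge of $S'$ which maps onto
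$\epsilon$ realizes $e_j$ in $S'$. We apply the first case to the trivial
collapse of $S'$. This proves the claim.

\smallskip
Join $S_L$ to $S_2$ by a chain of $D$ collapses and inverses of collapses. If
$B$ is cyclic, we can take $D\leq 2$. Otherwise we can take $D\leq
d_B(G_2,G_L)+2$, where the two additional steps remove vertices of valence two.
It is therefore enough to show that $D\geq L-4$.

Suppose to the contrary that $j=L-D-1\geq 4$. Let $S^*$ be obtained from $S_2$
by collapsing all edges outside the $B$-orbit of $e_2$. By $D+1$ applications
of the claim, $e_j$ is realized in $S^*$.

Among the first three translates of $e_2$ crossed by $g_{02}(e_0)$, two are
crossed in the same direction. Call them $x\prec ax$, where $a\in B$, and let
$\gamma$ be the legal path from $x$ to $ax$. It lies on the axis of $a$, and it
crosses at most one translate of $e_2$ between $x$ and $ax$. Thus the
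translation length of $a$ in $S^*$ is at most two edges.

On the other hand, the legal path $g_{2j}(\gamma)$ begins with $g_{2j}(x)$ and
ends with $a\,g_{2j}(x)$. The initial piece $g_{2j}(x)$ crosses $B$-translates
$y_1,\dots,y_p$ of $e_j^{\pm1}$, in this order, where $p\geq 2^{j-2}\geq 4$.
Afterwards $g_{2j}(\gamma)$ crosses $ay_1$. Since $e_j$ is realized in $S^*$,
there are edges of $S^*$ with
\[\epsilon_1\prec\dots\prec\epsilon_p\prec a\epsilon_1.\]
So the translation length of $a$ in $S^*$ is at least four edges. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Identify each $G_i$ with a member of a fixed finite list of graphs. For $i<j$,
let $M_{ij}(e,e')$ be the number of times $g_{ij}(e)$ crosses the edge $e'$ in
either direction. Since there is no cancellation, $M_{ik}=M_{ij}M_{jk}$ for
$i<j<k$.

Label the pair $i<j$ with the two graphs from the list and with the matrix
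obtained from $M_{ij}$ by replacing all entries larger than $2$ by $2$. The
number of labels depends only on $n$. By Ramsey's theorem we can pass to a
subsequence in which all pairs have the same label, and its length is as large
as we wish if $L$ is large. All graphs in the subsequence are then identified
with a single graph. The common truncated matrix $\overline M$ is equal to the
truncation of $\overline M^2$. There are two cases.

\smallskip
{\sl Case 1:} $\overline M(e,e)\leq 1$ for every edge $e$.

Write $e\to e'$ if $\overline M(e,e')\neq 0$. This relation is transitive. If
$e\to e'\to e$ for distinct edges, then also $e\to e$, and
\[\overline M^2(e,e)\geq\overline M(e,e)^2+
\overline M(e,e')\overline M(e',e)\geq 2,\]
which is impossible. So we can number the edges in such a way that the image of
the $k$-th edge crosses only the first $k$ edges.

Let $X^i_k\subset G_i$ be the union of the vertices and the first $k$ edges.
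For $i<j$ we have $g_{ij}(X^i_k)\subset X^j_k$, and hence
$\F(X^i_k)\sqsubset\F(X^j_k)$. The graphs $X^i_k$ and $X^j_k$ are isomorphic,
so (\ref{complexity}) shows that $\F(X^i_k)=\F(X^j_k)$. Lemma \ref{flag} gives
$\dT(G_i,G_j)\leq C_1$.

\smallskip
{\sl Case 2:} $\overline M(e,e)=2$ for some edge $e$.

Renumber the subsequence consecutively. Choose lifts $e_i\subset T_i$ of $e$
successively so that the image of $e_i$ crosses $e_{i+1}$. Then $g_{ij}(e_i)$
crosses $e_j$ for all $i<j$. Thus $R_{ij}$ contains $1$, and it has at least
two elements.

The return sets are monotone:
\[R_{ij}\subset R_{i'j'}\quad\text{for } i'\leq i<j\leq j'.\]
Indeed, $g_{i'j}(e_{i'})$ contains $g_{ij}(e_i)$, and the image of a path which
crosses $ae_j$ crosses $ae_{j'}$. Let $B_{ij}$ be the smallest free factor
containing $R_{ij}$. Apply Ramsey's theorem again, labeling $i<j$ with the rank
of $B_{ij}$. We obtain a subsequence of length at least $\max\{K+6,7\}$ on
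which this rank is constant.

Each $B_{ij}$ in this subsequence is contained in the factor $B$ defined by the
first and the last index. Nested free factors of equal rank coincide, so
$B_{ij}=B$ throughout. Lemma \ref{key} now gives the second alternative.
\end{proof}

\section{Folding paths and the distance formula}\label{folding}

The maps along a folding path need not send vertices to vertices. This is
easily corrected.

\begin{lemma}\label{normal}
If $(G_t)$ is a folding path and $t_0<\dots<t_L$, then the graphs
$G_{t_0},\dots,G_{t_L}$ form a legal sequence.
\end{lemma}
\begin{proof}
Call an edge path legal if it is legal for the train track structure. Let
$f_i:G_{t_i}\to G_{t_{i+1}}$ be the folding map. In the interior of each edge
of $G_{t_{i+1}}$ choose a closed interval which contains no image of a vertex
of $G_{t_i}$. Let $h$ be the self-map of $G_{t_{i+1}}$ which stretches each of
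these intervals over its edge and collapses the remaining two pieces of the
edge to its endpoints. Then $h$ is homotopic to the identity, and $g_i=h\circ
f_i$ sends vertices to vertices.

Let $\gamma$ be a legal edge path. Then $f_i(\gamma)$ is legal. The edge path
$g_i(\gamma)$ is obtained from it by completing or deleting the partial edges
at its two ends. This creates no new turn, so $g_i(\gamma)$ is legal.
\end{proof}

A folding path is a continuous path in Outer space. Every point of Outer space
has a neighborhood in which all graphs collapse onto the given one. So we can
choose a finite set of \emph{sample times}, containing the endpoints, such that
$\dT(G_s,G_t)\leq c$ whenever $s,t$ lie between the same two consecutive sample
times.

\begin{lemma}\label{unit}
For every $K'$ there is a number $R=R(K',n)$ with the following property. If
$s<t$ are sample times on a folding path and $\dT(G_s,G_t)\geq R$, then there
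are $s\leq s'<t'\leq t$ and a free factor $B$ of rank at least two with
$d_B(G_{s'},G_{t'})\geq K'$.
\end{lemma}
\begin{proof}
Let $L=L(K',n)$ be as in Proposition \ref{dichotomy}. Put $q=C_1+c+1$ and
$R=Lq$. For $0\leq i\leq L$, let $t_i\geq s$ be the first sample time with
$\dT(G_s,G_{t_i})\geq iq$. This distance is at most $iq+c$. Hence the graphs
$G_{t_i}$ have pairwise distance greater than $C_1$. By Lemma \ref{normal} they
form a legal sequence, and the second alternative of Proposition
\ref{dichotomy} must hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
The first inequality is Proposition \ref{lower}. For the second, let $K\geq
K_0$ be given. With $M$ as in Theorem \ref{bf}, put
\[K'=M(M(K+M)+2),\qquad R=R(K',n).\]

Join $G$ to $G'$ by a folding path $(G_t)$. Let $s_0$ be its initial time. As
long as possible, let $s_{i+1}$ be the first sample time after $s_i$ with
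$\dT(G_{s_i},G_{s_{i+1}})\geq R$. Suppose that the process stops with $s_m$.
Then
\begin{equation}\label{count}
\dT(G,G')\leq(m+1)(R+c).
\end{equation}
By Lemma \ref{unit}, each interval $[s_i,s_{i+1}]$ contains a subinterval whose
endpoints have distance at least $K'$ in some $\FS(B)$. Choose one such $B$ for
each $i$, and let $m_B$ be the number of intervals for which the class $B$ is
chosen.

By Theorem \ref{bf}(1), the path $\pi_B(G_t)$ is cut into pieces of diameter at
most $M$ whose division points form an $M$-quasi-geodesic. Each of the $m_B$
subintervals contains at least $K'/M-2=M(K+M)$ entire pieces. If $m_B\geq 1$,
it follows that
\[d_B(G,G')\geq m_B(K+M)-M\geq m_BK\geq K.\]
Summing over $B$ gives
\begin{equation}\label{sum}
m=\sum_Bm_B\leq\frac1K\sum_B[d_B(G,G')]_K.
\end{equation}
Together with (\ref{count}), this is the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
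For (1), take any folding path and define the times $s_i$ as in the last proof.
The pieces between consecutive times, and the final piece, have uniformly
bounded diameter in $\TG$. A subpath of a folding path is a folding path, so
(\ref{sum}) applies to $[s_i,s_j]$ and gives
\[j-i\leq\frac1K\sum_B[d_B(G_{s_i},G_{s_j})]_K.\]
Replacing a marked graph by its rose moves each projection by at most one. For
$K\geq K_0+4$, Proposition \ref{lower} therefore bounds the right hand side by
a uniform multiple of $\dT(G_{s_i},G_{s_j})+1$. So the graphs $G_{s_i}$ form a
uniform quasi-geodesic.

For (2), we recall the construction in \cite{BF14b}. For each color $\kappa$,
the graphs $\FS(B)$ of this color are assembled by the method of \cite{BBF15}
into a hyperbolic space $\mathcal{C}_\kappa$. The group $\Out(F_n)$ acts on the
product of these spaces, permuting the factors. The distance estimate of
\cite[Theorem 4.13]{BBF15} provides thresholds $K_1\leq K_2$, where $K_1$ is a
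large parameter of the construction, and a number $C$ such that
\[\frac1C\sum_B[d_B(p,q)]_{K_2}-C\leq d_{\mathcal{C}_\kappa}(p,q)\leq
C\sum_B[d_B(p,q)]_{K_1}+C.\]
Here $B$ runs over the classes of color $\kappa$. A point $p\in\FS(B')$
projects to itself if $B=B'$, and to $\pi_B(B')$ otherwise.

Fix a rose $G$ and base points $p_\kappa\in\FS(B_\kappa)$. By Lemma
\ref{lipschitz} and Theorem \ref{bf}(2), for every $B$ of color $\kappa$ the
projection of $p_\kappa$ is within uniformly bounded distance of $\pi_B(G)$.
Thus for $\phi\in\Out(F_n)$, the projections of the base point of the product
and of its image under $\phi$ have distance $d_B(G,\phi G)$ in $\FS(B)$, up to
a bounded error. Such an error can be absorbed by changing the thresholds. By
Theorem \ref{formula}, both the upper and the lower estimate, summed over the
colors, are comparable to $\dT(G,\phi G)$.
\end{proof}

\section{Transvections and hyperbolic spaces}\label{actions}

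We use the following facts about isometric actions on hyperbolic geodesic
spaces; see \cite[Section 3]{CCMT15}.
\begin{enumerate}
\item[(a)] An isometry is loxodromic if and only if its stable translation
length is positive. It then fixes exactly two boundary points, and each of them
is fixed by its centralizer.
\item[(b)] A group without loxodromic elements has bounded orbits or fixes a
unique boundary point.
\item[(c)] On the stabilizer of a boundary point there is a homogeneous
quasimorphism $\beta$, the \emph{Busemann quasimorphism}, which is nonzero
precisely on the loxodromic elements.
\end{enumerate}
A homogeneous quasimorphism is invariant under conjugation and additive on
commuting elements.

The main step is a vanishing result in rank three.

\begin{lemma}\label{vanish}
Let $F$ be free with basis $w,x,y$, and let $\beta$ be a homogeneous
quasimorphism on a characteristic subgroup $F_0$ of finite index. Suppose that
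$\beta$ is invariant under a finite index subgroup of the stabilizer of $w$ in
$\Aut(F)$. Then $\beta$ vanishes on the powers of $w$ which lie in $F_0$.
\end{lemma}
\begin{proof}
Let $Q=F/F_0$ and let $m$ be the order of $Q$. For $g\in F$ put
\[b(g)=\beta(gw^mg^{-1}).\]
Since $\beta$ is invariant under conjugation in $F_0$, this defines a function
$b$ on $Q$. We show that $b=0$.

Let $D$ be the automorphism $x\mapsto xw$ which fixes $w$ and $y$. A word $z\in
F_0$ defines a loop in the Cayley graph of $Q$. For the $i$-th occurrence of a
letter $x^{\eta_i}$ in $z$, where $\eta_i=\pm1$, let $g_i$ be the prefix of $z$
which ends just after this letter if $\eta_i=1$, and just before it if
$\eta_i=-1$. Thus $g_i$ represents the terminal vertex of the corresponding
$x$-edge. We have
\[D^k(z)=\Big(\prod_ig_iw^{\eta_ik}g_i^{-1}\Big)z.\]
Let $k$ be a multiple of $m$ for which $D^k$ preserves $\beta$. All factors lie
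in $F_0$, and their number does not depend on $k$. Hence
\[\beta(z)=\beta(D^kz)=\frac km\sum_i\eta_ib(g_i)+O(1),\]
where the error is independent of $k$. It follows that $\sum_i\eta_ib(g_i)=0$.

Consider the cochain on the Cayley graph of $Q$ which has the value $b(qx)$ on
the edge from $q$ to $qx$, and which vanishes on the edges labeled $w$ and $y$.
We have shown that it vanishes on all loops, so it is a coboundary. Thus there
is a function $f:Q\to\mathbb{R}$ with
\begin{equation}\label{coboundary}
f(qy)=f(q)\quad\text{and}\quad b(q)=f(q)-f(qx^{-1})\qquad(q\in Q).
\end{equation}
In particular, the sum of $b$ over every coset $q\langle x\rangle$ is zero. So
$b$ is orthogonal in $\ell^2(Q)$ to every function which is invariant under
right multiplication by $x$.

The function $b$ and the hypothesis of the lemma depend only on $w$. We can
therefore apply the last conclusion to the bases $(w,y,x)$ and
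$(w,x^{-1}yx,x)$. We find that $b$ is orthogonal to all functions which are
right invariant under $y$, and to all functions which are right invariant under
$x^{-1}yx$. In (\ref{coboundary}), the function $f$ is of the first kind, and
$q\mapsto f(qx^{-1})$ is of the second kind. Hence $b$ is orthogonal to itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invisible}]
We may assume that $w\neq 1$. Let $F'=\langle u,x,y\rangle*A$, and let
$\Aut(F';w)$ be the stabilizer of $w$ in $\Aut(F')$. There is a homomorphism
\[E=F'\rtimes\Aut(F';w)\to\Out(F_n)\]
which sends $v\in F'$ to the transvection $t\mapsto tv$, and which extends
automorphisms of $F'$ by $t\mapsto t$. It maps $w$ to $\tau$. So it suffices to
show the following: if a normal subgroup $E_0$ of finite index $m$ in $E$ acts
on a hyperbolic space, then $w^m$ is not loxodromic.

Suppose that $w^m$ is loxodromic. Let $\xi$ be one of its fixed points and let
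$\beta$ be the Busemann quasimorphism at $\xi$. Let $r\in\Aut(F';w)$ be the
automorphism $u\mapsto uw$ which fixes $x$, $y$ and $A$. It commutes with $w$
in $E$. Thus $r^m$ fixes $\xi$, and
\[\beta((wr)^m)=\beta(w^m)+\beta(r^m).\]
Since $\beta(w^m)\neq 0$, at least one of $r^m$ and $(wr)^m$ is loxodromic,
with $\xi$ as a fixed point. The element $r$ commutes with $w,x,y$. The element
$wr$ commutes with $w$, $u^{-1}xu$ and $u^{-1}yu$. Accordingly, put
\[F=\langle w,x,y\rangle\qquad\text{or}\qquad
F=\langle w,\,u^{-1}xu,\,u^{-1}yu\rangle.\]
In both cases $F$ is free on the three listed elements, and by (a) the group
$F\cap E_0$ fixes $\xi$.

In both cases we also have $F'=(A*\langle u\rangle)*_{\langle w\rangle}F$. So
every automorphism of $F$ which fixes $w$ extends by the identity on $A*\langle
u\rangle$ to an element of $\Aut(F';w)$. The extensions which lie in $E_0$
commute with $w^m$. They therefore fix $\xi$, and conjugation by them preserves
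$\beta$. Now restrict $\beta$ to a characteristic finite index subgroup of $F$
contained in $E_0$. Lemma \ref{vanish} shows that $\beta(w^m)=0$, which is a
contradiction.

For the last statement of the theorem, let $w$ be an element of a basis of $A$.
Then $\tau$ is a Nielsen automorphism. In every diagonal action of a finite
index subgroup on a finite product of hyperbolic spaces, the displacement of
the powers of $\tau$ grows sublinearly. But their word length grows linearly
\cite{A02}.
\end{proof}

\begin{remark}
The image of $E$ fixes the conjugacy class of $w$. Thus the first statement of
Theorem \ref{invisible} also holds for actions of finite index subgroups of the
stabilizer of this class. For $n\geq 5$, a primitive element therefore has no
counterpart of the curve graph of an annulus on which the twist $\tau$
translates.
\end{remark}

Call an element of $\Out(F_n)$ \emph{invisible} if none of its powers is
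loxodromic for any action of a finite index subgroup of $\Out(F_n)$ on a
hyperbolic space. This property is invariant under conjugation and under taking
nonzero powers and roots.

\begin{lemma}\label{products}
\begin{enumerate}
\item A product of two commuting invisible elements is invisible.
\item Let $N$ be a subgroup consisting of invisible elements, and let $\psi$ be
an invisible element which normalizes $N$. Then $\nu\psi$ is invisible for
every $\nu\in N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be a normal subgroup of finite index $m$ which acts on a hyperbolic
space.

If $g,h$ commute and $(gh)^m$ is loxodromic, then $g^m$ and $h^m$ fix its fixed
points. By additivity of the Busemann quasimorphism, one of them is loxodromic.
This shows (1).

For (2), write $(\nu\psi)^{mk}=\nu_k\psi^{mk}$, where $\nu_k\in N\cap H$. If
$N\cap H$ has bounded orbits, then the displacement of $\nu_k\psi^{mk}$ is
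sublinear in $k$. Otherwise $N\cap H$ fixes a unique boundary point by (b), and
$\psi^m$ fixes this point as well. The Busemann quasimorphism vanishes on
$\nu_k$ and on $\psi^{mk}$. So it is bounded on the powers of $(\nu\psi)^m$,
and hence it vanishes on them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
If $\Phi$ grows exponentially, then it has positive translation length in the
action of \cite{BF14b}. A finite index subgroup preserves the factors of the
product, and a power of $\Phi$ is loxodromic on one of them.

Now let $\Phi$ grow polynomially. We show by induction on the rank of $A$ that
$\Phi$ is invisible. This is clear if the rank is at most one.

Conjugation of $A$ by an element $w\in A$, extended by the identity on $A'$, is
equal in $\Out(F_n)$ to conjugation of $A'$ by $w^{-1}$. This is a product of
commuting transvections by $w^{\pm1}$. By Theorem \ref{invisible} and Lemma
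\ref{products}(1), it is invisible. By Lemma \ref{products}(2), we may
therefore change $\Phi$ by an inner automorphism of $A$. We may also replace
$\Phi$ by a power.

A power of $\Phi$ preserves a one-edge free splitting of $A$ \cite{BFH05}. So
we may assume that one of the following holds.

In the first case $A=A_1*A_2$, and $\Phi$ preserves both factors. Then $\Phi$
is the product of its two restrictions, each extended by the identity. These
commute and grow polynomially, and they are invisible by induction. Lemma
\ref{products}(1) applies.

In the second case $A=A_1*\langle t\rangle$, with $\Phi(A_1)=A_1$ and
$\Phi(t)=ta$ for some $a\in A_1$. Let $\psi$ be the restriction of $\Phi$ to
$A_1$, extended by the identity. It is invisible by induction. It normalizes
the group $N$ of the transvections $t\mapsto tv$ with $v\in A_1$, and these are
invisible by Theorem \ref{invisible}. Since $\Phi\in N\psi$, Lemma
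\ref{products}(2) completes the proof.
\end{proof}

We end with two questions.

\medskip\noindent
{\bf Question 1:} Does $\Out(F_n)$, with its ordinary word metric, admit a
quasi-isometric embedding into a finite product of hyperbolic spaces if no
equivariance is required? Does it admit an equivariant one for $n=3$ or $n=4$?

\medskip\noindent
{\bf Question 2:} What is the largest dimension of a quasi-flat in $\TG$? By
Theorem \ref{embedding} it is bounded in terms of the number of colors, but we
do not expect this bound to be sharp.

\end{document}
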